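# Finite generation implies stratification for finite symmetric tensor categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite symmetric tensor category in positive characteristic with finitely generated cohomology is stratified and costratified by its cohomology ring. This applies unconditionally to all finite supergroup schemes and to all higher Verlinde categories. The main step is a thick subcategory theorem for every $\mathbb E_\infty$-algebra of positive characteristic with finitely generated homotopy ring.

## 1. Introduction

Let $\mathcal C$ be a finite symmetric tensor category over an algebraically closed field $k$ of characteristic $p>0$, and put $H=\operatorname{Ext}^*_{\mathcal C}(\mathbf 1,\mathbf 1)$. Etingof and Ostrik [EO1] conjecture that the following always holds.

**(Fg)** $H$ is a finitely generated algebra, and each $\operatorname{Ext}^*_{\mathcal C}(X,Y)$ is a finitely generated $H$-module.

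Barthel, Benson, Iyengar, Krause and Pevtsova [BBIKP] proved that the representations of a finite flat group scheme are stratified and costratified by cohomology. They reduce to the case of a field, where the proof rests on structure theory specific to group schemes. We show that, over an algebraically closed field, (Fg) alone suffices in any finite symmetric tensor category.

### Previous results

Nakano, Vashaw and Yakimov [NVY, Conjecture E] conjecture that the Balmer spectrum of the stable category of $\mathcal C$ is $\operatorname{Proj}H$. In positive characteristic this is known, together with stratification, for:

- finite groups [BCR, BIK3];
- finite group schemes [FP, BIKP1];
- unipotent finite supergroup schemes [BIKP2].

See [Sh, §2] for a recent account. The preprint [V8] treats the category $\mathrm{Ver}_8^+$.

Benson and Etingof [BE] raised the question of stratification for the categories $\mathrm{Ver}_{p^n}$, over which all finite symmetric tensor categories are now known to fibre [CF]. Assuming (Fg), Bergh, Plavnik and Witherspoon [BPW] reduced the tensor product property for support varieties to periodic objects.

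### New results

Let $\mathcal T=\operatorname{Ind}D^b(\mathcal C)$. For a finite group scheme $G$ this is the category $\operatorname{Rep}(G,k)$ of [BBIKP]. Spectra of graded rings always consist of homogeneous primes. For compact $X$, let $V(X)$ be the support of $\operatorname{End}^*(X)$.

**Theorem A.** *If $\mathcal C$ satisfies* (Fg), *then $\mathcal T$ is stratified and costratified by $H$. In particular:*

1. *Localising tensor ideals of $\mathcal T$, and Hom-closed colocalising subcategories of $\mathcal T$, correspond bijectively to subsets of $\operatorname{Spec}H$. For the big stable category they correspond to subsets of $\operatorname{Proj}H$.*
2. *$\operatorname{Spc}D^b(\mathcal C)\cong\operatorname{Spec}H$ and $\operatorname{Spc}\operatorname{stab}(\mathcal C)\cong\operatorname{Proj}H$.*
3. *$V(X\otimes Y)=V(X)\cap V(Y)$ for all $X,Y\in D^b(\mathcal C)$.*

We do not prove (Fg) in general. It holds for finite supergroup schemes [Dr] and for $\mathrm{Ver}_{p^n}$ [BE, Theorem 1.4], and it passes to Deligne products by the Künneth formula. This gives:

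**Corollary B.** *The conclusions of Theorem A hold for the representations of every finite supergroup scheme over $k$ ($p$ odd), for every $\mathrm{Ver}_{p^n}$, and for Deligne products of these categories.*

The main ingredient is the following theorem.

**Theorem C.** *Let $B$ be an $\mathbb E_\infty$-algebra over a field of characteristic $p$, with $\pi_*B$ a finitely generated algebra. If $M,N$ are perfect $B$-modules and $V(M)\subseteq V(N)$, then $M\in\operatorname{thick}(N)$. Hence $\operatorname{Spc}\operatorname{Perf}(B)\cong\operatorname{Spec}\pi_*B$.*

There is no connectivity, evenness, formality or regularity hypothesis. Mathew [Ma] proved the analogue in characteristic zero by constructing residue fields. At odd primes, $\mathbb E_\infty$-rings need not map to any field [Ri].

Theorem C applies to $C^*(X;\mathbb F_p)$ for every space $X$ with finitely generated mod $p$ cohomology. For H-spaces and many classifying spaces, this case follows from [BCHV].

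### Method

Sections 3–5 prove Theorem C. We show that two points of $B$ which agree on homotopy can be joined by a path, one cell of $B$ at a time. The obstructions give invariant functions, and idempotents in symmetric group algebras force these functions to be constant.

Section 6 uses the Frobenius functor of [EO2] to show that the ideal generated by a commutative algebra in $\mathcal C$ is determined by its variety. Section 7 applies this to the diagonal of $\mathcal C\boxtimes\mathcal C$.

Attaching cells follows [Ma]. The use of idempotents is inspired by J. Smith's construction of finite spectra [Ra], and Lemma 3.2 by the James filtration argument of [DHS].

## 2. Preliminaries

We work with stable $\infty$-categories. In this section $\mathcal T$ is any rigidly-compactly generated symmetric monoidal one. We write $\langle N\rangle$ for the thick tensor ideal of compact objects generated by $N$, and $\operatorname{Loc}^\otimes(N)$ for the localising ideal.

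A graded-commutative ring and its even part have the same spectrum, and we take ideals in the even part. For an ideal $I$ with chosen generators $a_i$, put $X/\!\!/I=X\otimes\bigotimes_i\operatorname{cone}(a_i)$. We use the following standard facts; see [BIK1, BIK2].

- A power of $I$ kills $X/\!\!/I$. If a power of $I$ kills $X$, then $X\in\operatorname{thick}(X/\!\!/I)$.
- For compact $N$, finite localisation gives a commutative algebra $L_N$, which is a sequential colimit of compact objects. One has $L_N\otimes X=0$ exactly when $X\in\operatorname{Loc}^\otimes(N)$. For compact $X$ this means $X\in\langle N\rangle$.
- Suppose $H=\operatorname{End}^*(\mathbf 1)$ is a finitely generated algebra and graded Homs between compact objects are finite over it. The $\mathfrak p$-local, $\mathfrak p$-torsion objects form the ideal $\Gamma_{\mathfrak p}\mathcal T=\operatorname{Loc}^\otimes((\mathbf 1/\!\!/\mathfrak p)_{\mathfrak p})$. The functors $\Gamma_{\mathfrak p}$ jointly detect zero. For compact $X$, one has $\mathfrak p\in V(X)$ exactly when $(X/\!\!/\mathfrak p)_{\mathfrak p}\ne0$.

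**Lemma 2.1.** *In the last situation, let $G',G''\in\Gamma_{\mathfrak p}\mathcal T$ be dualisable in the $\mathfrak p$-local category. If $G'\otimes G''=0$ and $\operatorname{Loc}^\otimes(G'\oplus G'')=\Gamma_{\mathfrak p}\mathcal T$, then $G'=0$ or $G''=0$.*

*Proof.* The dual of $G'$ is a retract of $G'^\vee\otimes G'\otimes G'^\vee$, so it also annihilates $G''$, and symmetrically. Thus $\operatorname{Loc}^\otimes(G')$ and $\operatorname{Loc}^\otimes(G'')$ are mutually orthogonal, and $\Gamma_{\mathfrak p}\mathbf 1=X'\oplus X''$ splits accordingly.

Since $H$ is noetherian, $\operatorname{End}^*(\Gamma_{\mathfrak p}\mathbf 1)$ is the graded $\mathfrak p$-adic completion of $H_{\mathfrak p}$ [GM]. This ring is graded local, so $X'=0$ or $X''=0$. Finally, $G'=G'\otimes X'$ and $G''=G''\otimes X''$. ∎

**Lemma 2.2.** *For every $c$ there are $n\geq1$ and a nonzero idempotent $\varepsilon\in k\Sigma_n$ that kills every $k\Sigma_n$-module of dimension at most $c^n$. Consequently, if $X$ is an object of $\mathcal C$, or a finite cell module over an $\mathbb E_\infty$-$k$-algebra, then $\varepsilon X^{\otimes n}=0$ for some nonzero idempotent $\varepsilon$.*

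*Proof.* The partition $((p-1)r,\dots,2(p-1),p-1)$ of $n=(p-1)r(r+1)/2$ is a $p$-core with all hook lengths below $pr$. Its Specht module is simple, of dimension at least $n!/(pr)^n$. This exceeds $c^n$ for large $r$. Take a corresponding primitive idempotent.

For $X\in\mathcal C$, apply this to $\operatorname{Hom}(P,X^{\otimes n})$ with $P$ a projective generator; its dimension grows at most exponentially. If $X$ is a module with $c$ cells, then $X^{\otimes n}$ has a finite equivariant filtration whose associated graded is extended from a graded $k\Sigma_n$-module of dimension $c^n$. ∎

## 3. Killing homotopy classes

In Sections 3–5, "algebra" means $\mathbb E_\infty$-algebra over $\mathbb K=k^{tS^1}$ unless stated otherwise. Here $\pi_*\mathbb K=k[u^{\pm1}]$ with $|u|=2$.

A **probe** $(R,T)$ consists of an algebra $R$ and a nonzero $\mathbb E_1$-algebra $T$ in $R$-modules. An **extension** of it is a probe $(R',T')$ with an algebra map $R\to R'$ and a compatible $\mathbb E_1$-map $T\to T'$. For $r,r'\in\pi_*R$, write $r\sim r'$ if $r-r'$ is nilpotent in $\pi_*T$. This relation persists in extensions. We record two facts.

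**(P1)** Any two probes have a common extension, their tensor product over the graded field $\mathbb K$.

**(P2)** If $I\subseteq\pi_0R$ is finitely generated and $I\sim0$, then $T\otimes_R\operatorname{End}(R/\!\!/I)\ne0$. Any $r\in\pi_0R$ that is nilpotent in this algebra satisfies $r\sim0$, by the same statement applied to $T[1/r]$.

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. An **$\Omega$-probe** is a probe over $\mathbb K\otimes_k\Omega$. Statement (P1) also holds for these.

**Lemma 3.1.** *Let $(R,T)$ be a probe and $r\in(\pi_0R)^n$. Let $\mathfrak a$ be the kernel of the resulting map $k[t_1,\dots,t_n]\to\pi_0T$. Suppose the ideal $\mathfrak q$ of $\gamma\in\Omega^n$ over $k$ is a minimal prime of $\mathfrak a$. Then there is an extension to an $\Omega$-probe in which $r\sim\gamma$.*

*Proof.* Order the variables so that $\gamma_1,\dots,\gamma_d$ is a transcendence basis of $k(\gamma)$, and put $\kappa=k(t_1,\dots,t_d)$. Then $W=\pi_*T_{\mathfrak q}$ is a nonzero module over the finite local $\kappa$-algebra $(k[t]/\mathfrak a)_{\mathfrak q}$.

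The elements $t_i-\gamma_i$ with $i\le d$ form a regular sequence on $W\otimes_k\Omega$, with quotient $W\otimes_\kappa\Omega$. The localisation of this quotient at $(t-\gamma)$ is nonzero, and the remaining $t_i-\gamma_i$ act nilpotently on it. Coning them off therefore leaves a nonzero module.

So we may take $R'=R\otimes_k\Omega$ and $T'=T_{\mathfrak q}\otimes_R\operatorname{End}_{R'}(R'/\!\!/(r-\gamma))$. ∎

**Lemma 3.2.** *Let $D$ be the free $\mathbb E_2$-$\mathbb F_p$-algebra on a class of degree $d>0$, with $d$ odd if $p$ is odd. Let $(R,T)$ be a probe, and let $D\to R$ be an $\mathbb E_2$-map under which all classes of positive degree are $\sim0$. Then the $\mathbb E_1$-$R$-algebra $T\otimes_D\mathbb F_p$ is nonzero.*

*Proof.* Give the generator weight one. The bar construction $\mathbb F_p\otimes_D\mathbb F_p$ has homotopy $H_*(\Omega S^{d+2})=\mathbb F_p[z]$, with $z$ primitive of weight one. So the Koszul dual of $D$ has as its homotopy the divided power algebra $\bigotimes_{i\geq0}\mathbb F_p[v_i]/(v_i^p)$. It is formal, because degree is proportional to weight.

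Koszul duality for weight-connected algebras of finite type now gives an equivalence of augmented weight-graded $\mathbb E_1$-algebras
$$D\simeq\bigotimes_{i\ge0}D_i.$$
Here $\pi_*D_i=\Lambda(e_i)\otimes\mathbb F_p[b_i]$ for odd $p$. For $p=2$, we have $\pi_*D_i=\mathbb F_2[e_i]$ and put $b_i=e_i^2$. The weights of $e_i$ and $b_i$ are $p^i$ and $p^{i+1}$.

Put $M_r=D\otimes_{D_{<r}}\mathbb F_p$, so that $\operatorname{colim}M_r=\mathbb F_p$. Let $\iota\colon M_r\to M_r'$ be the cone of right multiplication by $e_r$. The module $M_r$ has cells only in weights below $p^r$. The augmentation $M_r'\to\mathbb F_p$ is an equivalence in weights below $2p^r$. Hence the product $M_r\otimes_DM_r\to\mathbb F_p$ lifts to $M_r'$. By uniqueness of such lifts, the composite
$$M_r=D\otimes_DM_r\longrightarrow M_r\otimes_DM_r\longrightarrow M_r'$$
is $\iota$.

Suppose $T\otimes_D\mathbb F_p=0$. Then $T\to T\otimes_DM_r$ is null for some $r$, so $T\otimes_D\iota$ is null. Thus $e_r$ acts surjectively on the homotopy of $T\otimes_DM_r=T\otimes_{D_{<r}}\mathbb F_p$. It also acts nilpotently, since it does so on $\pi_*T$ and $\mathbb F_p$ is perfect over $D_{<r}$. Therefore $T\otimes_{D_{<r}}\mathbb F_p=0$.

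The $D_{<r}$-module $\bigotimes_{i<r}\operatorname{cone}(b_i)$ has finite-dimensional homotopy, so its weight filtration puts it in $\operatorname{thick}(\mathbb F_p)$. Its tensor product with $T$ must then vanish. But that tensor product is an iterated cone of commuting nilpotent operators on $T\ne0$, which is nonzero. This is a contradiction. ∎

**Proposition 3.3.** *For each $d$ there are natural additive operations $\theta_1,\theta_2,\ldots\colon\pi_dR\to\pi_0R$ on algebras with the following property. If $(R,T)$ is a probe, $y\in\pi_dR$, and $\theta_i(y)\sim0$ for all $i$, then $y$ maps to zero in $\pi_dR'$ for some extension $(R',T')$.*

*Proof.* Multiplying by a power of $u$, we may assume $d>0$. Let $F$ be the free $\mathbb E_\infty$-$\mathbb F_p$-algebra on $y$. By [CLM, Part I], $\pi_*F$ is free graded-commutative (polynomial if $p=2$) on the admissible Dyer–Lashof words in $y$ satisfying the excess condition.

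For odd $p$, take as the $\theta_i$ the words of even degree. For $p=2$, take the squares of all the words. Multiply by powers of $u$ to land in $\pi_0$. These operations are additive. The hypothesis says that all classes of positive degree in $\pi_*F$ are $\sim0$.

Call a generator *odd* if it has odd degree or if $p=2$. For an odd generator $e$, put $\xi e=Q^{(|e|+1)/2}e$ if $p$ is odd, and $\xi e=Q^{|e|+1}e$ if $p=2$. Then $\xi e$ is again an odd generator, and for odd $p$ the class $\beta\xi e$ is also a generator.

By [CLM, Part III], the homotopy of the free $\mathbb E_2$-algebra $D(e)$ maps isomorphically onto the subalgebra generated by the $\xi^ie$ and, for odd $p$, the $\beta\xi^{i+1}e$, where $i\geq0$. Hence
$$\pi_*F=\bigotimes_e\pi_*D(e)\otimes\mathbb F_p[z_1,z_2,\dots].$$
Here $e$ runs over the odd generators not of the form $\xi e'$. The $z_j$ are the remaining even generators, and occur only for odd $p$. Computing homotopy groups gives an equivalence of $F$-modules under $F$,
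$$\mathbb F_p\simeq\bigotimes_e(F\otimes_{D(e)}\mathbb F_p)\otimes\bigotimes_j\operatorname{cone}(z_j).$$

Let $T_1$ be the tensor product over $F$ of $T$, all the $F\otimes_{D(e)}\mathbb F_p$, and all the $\operatorname{End}(\operatorname{cone}(z_j))$. By Lemma 3.2 and nilpotence of the $z_j$, it is a filtered colimit of nonzero $\mathbb E_1$-algebras. So $T_1\ne0$.

For $X=\operatorname{cone}(z_j)$, the composite $X\to X\otimes X\to\operatorname{Sym}^2X$ is an equivalence, because $2$ is invertible and the top cell is odd. Hence $z_j$ acts as zero on $X$, and the unit of $\operatorname{End}(X)$ factors through $X$.

We obtain a map of $F$-modules $T\otimes_F\mathbb F_p\to T_1$ sending $1$ to $1$. Thus $(R\otimes_F\mathbb F_p,\ T\otimes_F\mathbb F_p)$ is a probe, and it is the required extension. ∎

## 4. Invariant functions are constant

**Proposition 4.1.** *Let $Q'\to Q$ and $Q'\to P'$ be maps of algebras, with $\pi_*Q$ finitely generated, and put $P=Q\otimes_{Q'}P'$. Let $\mathfrak n\subset\pi_0Q$ be an ideal with maximal radical, generated by finitely many elements coming from $Q'$. Put $N=Q/\!\!/\mathfrak n$. Assume:*

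*(i) $T\otimes_QP\neq0$ for every probe $(Q,T)$ with $\mathfrak n\sim0$.*

*(ii) If $X$ is extended from a perfect $Q'$-module, then $X\otimes N=0$ or $N\in\operatorname{thick}(X)$.*

*Let $f\in\pi_0P$ be such that $f\otimes1-1\otimes f$ is nilpotent in $P\otimes_QP\otimes_Q\operatorname{End}(N)$. Then $f-c$ is nilpotent in $P\otimes_Q\operatorname{End}(N)$ for some $c\in k$.*

*Proof.* Replacing $f$ by some $f^{p^r}$, we may assume that $f\otimes1-1\otimes f$ is zero in that algebra.

*Step 1: a pencil of modules.* Write $P'$ as a filtered colimit of finite cell modules under $Q'$. At a large enough stage we obtain a factorisation $Q\xrightarrow{\eta}G\to P$, extended from $Q'$, and a lift $s\colon Q\to G$ of $f$, such that
$$1\otimes s=f\otimes\eta\quad\text{in }\pi_0(P\otimes G\otimes\operatorname{End}N).$$
The map $P\otimes\eta$ is split by the multiplication of $P$.

Let $Q[\lambda]=Q\otimes_kk[\lambda]$, and put
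$$X=\operatorname{cone}(\eta)\otimes N,\qquad C=\operatorname{cone}(\eta-\lambda s)\otimes N\in\operatorname{Perf}(Q[\lambda]).$$
Over $P[\lambda]$, the map $(\eta-\lambda s)\otimes N$ is $1-\lambda f$ times the split monomorphism $\eta\otimes N$. Hence
$$P\otimes C\simeq(P[\lambda]\otimes X)\oplus Y,\qquad Y=(P[\lambda]\otimes N)/\!\!/(1-\lambda f).$$
As a $P$-module, $Y$ is $(P\otimes N)[1/f]$, with $\lambda$ acting as $1/f$.

*Step 2: removing $X$.* By Lemma 2.2, there is a least $n\ge1$ such that $\varepsilon X^{\otimes n}=0$ for a nonzero idempotent $\varepsilon\in k\Sigma_n$. For every nonzero idempotent $\varepsilon'\in k\Sigma_{n-1}$ we then have
$$N\in\operatorname{thick}(\varepsilon'X^{\otimes(n-1)}).\tag{1}$$
This is clear if $n=1$. Otherwise $\varepsilon'X^{\otimes(n-1)}$ is nonzero, killed by a power of $\mathfrak n$, and extended from $Q'$, so (ii) applies.

Put $Z=\varepsilon C^{\otimes n}$, a perfect $Q[\lambda]$-module killed by a power of $\mathfrak n$. Over $P[\lambda]$,
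$$P\otimes Z\simeq\bigoplus_{j=0}^n\varepsilon\operatorname{Ind}_{\Sigma_{n-j}\times\Sigma_j}^{\Sigma_n}\big(X^{\otimes(n-j)}\otimes Y^{\otimes j}\big).$$
The term $j=0$ vanishes, and the others lie in $\operatorname{thick}(Y)$. Since $\varepsilon k\Sigma_n$ is a nonzero projective right $k\Sigma_{n-1}$-module, the term $j=1$ has a summand $\varepsilon'X^{\otimes(n-1)}\otimes Y$. By (1), this summand generates $N\otimes Y$, and hence $Y$. Therefore
$$\operatorname{thick}(P\otimes Z)=\operatorname{thick}(Y)\quad\text{in }\operatorname{Perf}(P[\lambda]).\tag{2}$$

*Step 3: $f$ is algebraic.* By (2), $\lambda$ is invertible on $P\otimes Z$. Applying (i) to $\operatorname{End}_Q(Z/\!\!/\lambda)$ shows that $\lambda$ is invertible on $Z$.

Now $\pi_0\operatorname{End}_{Q[\lambda]}(Z)$ is finite over $(\pi_0Q/\mathfrak n^r)[\lambda]$ for some $r$, hence finite over $k[\lambda]$. As $\lambda$ is invertible on it, it is finite-dimensional. So a nonzero polynomial in $\lambda$ kills $Z$. By (2), a power of this polynomial kills $Y$. Thus $f$ is algebraic over $k$ in $\pi_0(P\otimes\operatorname{End}N)$.

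*Step 4: $f$ has only one value.* Add a constant to $f$ so that it becomes invertible on $P\otimes N$, and repeat Steps 1–3. Now $Y\simeq P\otimes N$ as a $P$-module.

The module $Z$ is perfect over $Q$, since a nonzero polynomial in $\lambda$ kills it. Decompose it as $\bigoplus_{c\ne0}Z_c$, with $\lambda-c$ nilpotent on $Z_c$. By (2), $f-c^{-1}$ is nilpotent on $P\otimes Z_c$. So $P\otimes Z_c\otimes_QZ_{c'}=0$ for $c\ne c'$, and (i) gives $Z_c\otimes_QZ_{c'}=0$.

Let $L_Z$ be the finite localisation of $Q$ away from $Z$. By (2), $L_Z\otimes P\otimes N=0$. So (i) gives $L_Z\otimes\operatorname{End}N=0$, that is, $N\in\operatorname{thick}(Z)$.

Lemma 2.1 now shows that only one $Z_c$ is nonzero. By (2), $f-c^{-1}$ is nilpotent on $P\otimes N$. ∎

## 5. The thick subcategory theorem

Let $B$ be an algebra with $\pi_*B$ finitely generated, and let $\mathfrak m=(b_1,\dots,b_m)$ be a maximal ideal of $\pi_0B$.

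A **point** on a probe $(R,T)$ is an algebra map $f\colon B\to R$ with $f(\mathfrak m)\sim0$. Given a map $B'\to B$, a **path** between two points is a homotopy between their restrictions to $B'$. We say that $B'$ **connects** if any two points on any probe are joined by a path after an extension.

**Lemma 5.1.** *Suppose $B'$ connects. Let $Q=B^{\otimes j}$ and $N=Q/\!\!/\mathfrak n$, where $\mathfrak n$ is generated by the $j$ copies of the $b_i$. If the $Q$-module $X$ is extended from a perfect $B'^{\otimes j}$-module, then $X\otimes N=0$ or $N\in\operatorname{thick}(X)$.*

*Proof.* Otherwise $(Q,\operatorname{End}(X\otimes N))$ and $(Q,L_X\otimes\operatorname{End}N)$ are both probes with $\mathfrak n\sim0$. Take a common extension $(R,T)$, and extend it further until the two maps $B'^{\otimes j}\to R$ are homotopic. The two base changes of $X$ then give the same $R$-module $X_R$.

The first probe gives an $\mathbb E_1$-map $\operatorname{End}(X_R)\to T$. The second gives $X_R\otimes_RT=0$. So $T$ is a retract of $\operatorname{End}(X_R)\otimes_RT=0$, a contradiction. ∎

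Let $B_0\to B$ be the map from the free algebra on $b_1,\dots,b_m$.

**Proposition 5.2.** *If $B_0\to B'\to B$ is a factorisation in which $B'$ is obtained from $B_0$ by attaching finitely many $\mathbb E_\infty$-cells, then $B'$ connects.*

*Proof.* For points $f,g$ and $b\in\pi_0B$, we have
$$\theta_i(f(b)-g(b))=f(\theta_ib)-g(\theta_ib)\sim0,$$
because $\pi_0B=k+\mathfrak m$. Applying Proposition 3.3 to each $f(b_j)-g(b_j)$ shows that $B_0$ connects.

Now suppose $B'$ connects, and let $B'\to B''\to B$, where $B''$ is obtained by attaching a cell to kill $y\in\pi_dB'$. Paths will always refer to $B'$.

Each point $f$ comes with a nullhomotopy of $f(y)$. Comparing these along a path $\psi$ gives an obstruction $o(\psi)\in\pi_{d+1}R$. It is natural in $R$ and additive under composition of paths. It vanishes exactly when $\psi$ extends over $B''$.

Fix $n$ and put
$$c(\psi)=(\theta_1o(\psi),\dots,\theta_no(\psi))\in(\pi_0R)^n.$$
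This is also additive. Let $\mathcal G\subseteq\Omega^n$ be the set of $\gamma$ such that $c(\ell)\sim\gamma$ for some loop $\ell$ at some point on some $\Omega$-probe.

*Step 1: $\mathcal G$ is a subgroup, and each $\gamma\in\mathcal G$ is realised at any given point on any $\Omega$-probe, after an extension.*

Pass to a common extension of the given probe and one realising $\gamma$. After a further extension, join the two points by a path and conjugate the loop by it. This does not change $c$. In particular, any two elements of $\mathcal G$ can be realised at the same point, so their difference lies in $\mathcal G$.

*Step 2: $\mathcal G$ is closed and defined over $k$.*

Put $Q=B\otimes B$ and $P=B\otimes_{B'}B$. The algebra $P$ carries the universal path, and $P^\circ=P\otimes_QB$ carries the universal loop. Let $\mathfrak a$ be the kernel of the map
$$k[t_1,\dots,t_n]\to\pi_0\big(P^\circ\otimes_B\operatorname{End}(B/\!\!/\mathfrak m)\big)$$
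given by $c$ of the universal loop. By (P2), on any probe,
$$a(c(\ell))\sim0\quad\text{for all }a\in\sqrt{\mathfrak a}\text{ and all loops }\ell\text{ at points}.\tag{3}$$

So $\mathcal G$ lies in the zero set $\mathcal V\subseteq\Omega^n$ of $\mathfrak a$. By Lemma 3.1, it contains every $k$-generic point of every component of $\mathcal V$. These points are dense, so $\mathcal V$ is the closure of $\mathcal G$ and is a subgroup.

Given $\gamma\in\mathcal V$, choose $\delta$ in the identity component of $\mathcal V$, generic over $k(\gamma)$. Both $\delta$ and $\gamma+\delta$ are $k$-generic points of components, so $\gamma\in\mathcal G$. Hence $\mathcal G=\mathcal V$.

The quotient of $\mathbb G_a^n$ by a closed subgroup embeds in a vector group [Sp, §3.4]. Therefore $\mathcal G$ is the common zero set of the additive polynomials in $\sqrt{\mathfrak a}$.

*Step 3: for each such additive polynomial $a$, and each path $\psi$ between points, $a(c(\psi))\sim0$.*

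Let $\phi\in\pi_0P$ be the value of $a\circ c$ on the universal path. We apply Proposition 4.1 with $Q'=B'\otimes B'$, $P'=B'$, and $\mathfrak n,N$ as in Lemma 5.1. Hypothesis (i) holds because $B'$ connects, and (ii) is Lemma 5.1.

Over $P\otimes_QP$ there are two universal paths with the same endpoints. They differ by a loop. By (3) and additivity, $\phi\otimes1-1\otimes\phi$ is nilpotent in $P\otimes_QP\otimes\operatorname{End}N$.

So $\phi$ is a constant plus a nilpotent in $P\otimes\operatorname{End}N$. Evaluating on the constant path, by the map $P\to B$, shows that this constant is zero. Now use (P2).

*Step 4: conclusion.*

Let $f,g$ be points on $(R,T)$. After an extension, a path $\psi$ joins them. By Lemma 3.1, we may extend to an $\Omega$-probe in which $c(\psi)\sim\gamma$ for some $\gamma\in\Omega^n$. Steps 2 and 3 give $\gamma\in\mathcal G$. By Step 1, after a further extension we can correct $\psi$ by a loop so that $c(\psi)\sim0$.

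Put $\widetilde R=R\otimes_QP$, with universal obstruction $o$. The previous paragraph and (P2) show that
$$T_n=T\otimes_R\operatorname{End}_{\widetilde R}\big(\widetilde R/\!\!/(\theta_1o,\dots,\theta_no)\big)\ne0.$$
This holds for every $n$. So $(\widetilde R,\operatorname{colim}T_n)$ is an extension in which all $\theta_io\sim0$. By Proposition 3.3, $o$ vanishes in a further extension. Thus $B''$ connects. ∎

**Proof of Theorem C.** We must show $L_N\otimes M=0$. This can be checked after extending the ground field and tensoring with $\mathbb K$, and these operations preserve the hypothesis on supports. So assume that $k$ is algebraically closed and uncountable, and that $B$ is a $\mathbb K$-algebra.

Suppose $L_N\otimes M\ne0$. Its homotopy has countable dimension over $k$. For an operator $a$ on a nonzero space of countable dimension, some $a-c$ with $c\in k$ is not invertible, since $k(t)$ has uncountable dimension. Apply this successively to algebra generators $a_i$ of $\pi_0B$, taking a cone each time. We obtain a maximal ideal $\mathfrak m=(a_i-c_i)$ with $(L_N\otimes M)/\!\!/\mathfrak m\ne0$.

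Then $\mathfrak m\in V(M)\subseteq V(N)$, so $N/\!\!/\mathfrak m\ne0$. The algebra $B$ is a filtered colimit of finite cell algebras $B'$ over $B_0$, and $N$ is extended from a perfect module over one of them. Proposition 5.2 and Lemma 5.1 give $B/\!\!/\mathfrak m\in\operatorname{thick}(N)$. Hence $L_N/\!\!/\mathfrak m=0$, a contradiction.

It follows that $\operatorname{thick}(N)=\operatorname{thick}(B/\!\!/I)$ whenever $V(N)=V(I)$. So $V$ has the tensor product property and classifies thick subcategories. The description of the spectrum follows from [Ba, Theorem 5.2]. ∎

## 6. Ideals generated by commutative algebras

We return to the finite symmetric tensor category $\mathcal C$. Tensor subcategories are understood to be closed under subquotients.

For an object with an action of $C_p=\langle g\rangle$, put $x=g-1$ and
$$\Phi_i=\frac{\ker x\cap\operatorname{im}x^{i-1}}{\ker x\cap\operatorname{im}x^i}\qquad(1\le i\le p-1).$$
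Both Tate cohomology objects, $\ker x/\operatorname{im}x^{p-1}$ and $\ker x^{p-1}/\operatorname{im}x$, have natural filtrations with quotients $\Phi_i$.

Put $\operatorname{Fr}_i(X)=\Phi_i(X^{\otimes p})$. These functors are additive and commute with symmetric tensor functors. Let $\mathsf L_i$ be the simple objects of $\mathrm{Ver}_p$. We use three published results.

**(F1)** The functor $\Phi=\bigoplus_i\Phi_i\boxtimes\mathsf L_i\colon\mathcal C\boxtimes\operatorname{Rep}C_p\to\mathcal C\boxtimes\mathrm{Ver}_p$ is symmetric monoidal [EO2].

**(F2)** There is a tensor subcategory $\mathcal C_{\rm ex}\subseteq\mathcal C$ admitting a symmetric tensor functor to $\mathrm{Ver}_p$. For each $X$, all sufficiently long composites $\operatorname{Fr}_{i_n}\cdots\operatorname{Fr}_{i_1}X$ lie in $\mathcal C_{\rm ex}$ [EO2].

**(F3)** Each $\operatorname{Fr}_i$ maps $\mathrm{Ver}_p$ into $\mathrm{sVec}$, to be read as $\mathrm{Vec}$ if $p=2$ [Os].

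For a finite group $\Pi$ and a central element $z$ with $z^2=1$, let $\operatorname{Rep}(\Pi,z)$ denote its representations with parity given by $z$. We take $z=1$ if $p=2$.

**Lemma 6.1.** *There is a tensor subcategory $\mathcal E\simeq\operatorname{Rep}(\Pi,z)$ of $\mathcal C$ such that, for each $X$, all sufficiently long composites $\operatorname{Fr}_{i_n}\cdots\operatorname{Fr}_{i_1}X$ lie in $\mathcal E$.*

*Proof.* By (F2) and (F3), long composites lie in the subcategory of $\mathcal C_{\rm ex}$ that maps to $\mathrm{sVec}$. By super-Tannakian reconstruction [De], this subcategory is $\operatorname{Rep}(G,z)$ for a finite supergroup scheme $G$.

There $\operatorname{Fr}_i=0$ for $i>1$, and $\operatorname{Fr}_1$ raises matrix coefficients to the $p$-th power. For large $r$, all $p^r$-th powers in $k[G]$ lie in the span of the idempotents. So the action on long composites factors through the finite group $\Pi=G(k)$. ∎

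Let $E=\langle g_1,\dots,g_n\rangle\cong C_p^n$ act on $X^{\otimes E}$ by permuting the factors. For $t\in k^n$, put $x_t=\sum t_i(g_i-1)$, so that $x_t^p=0$. We say that $x_t$ *acts freely* on a vector space if that space is free over $k[x_t]/(x_t^p)$.

**Lemma 6.2.** *Let $S$ be a simple object with projective cover $P_S$. Suppose $S$ is not a composition factor of any $n$-fold composite $\operatorname{Fr}_{i_n}\cdots\operatorname{Fr}_{i_1}X$. Then $x_t$ acts freely on $\operatorname{Hom}(P_S,X^{\otimes E})$ for generic $t$.*

*Proof.* The case $n=1$ is immediate. In general, write $E=\langle g_1\rangle\times E'$ and apply $\Phi$ with respect to $g_1$. By (F1), there is an $E'$-equivariant isomorphism
$$\Phi(X^{\otimes E})\cong\Big(\bigoplus_i\operatorname{Fr}_i(X)\boxtimes\mathsf L_i\Big)^{\otimes E'}.$$
So each $\Phi_j(X^{\otimes E})$ is a direct sum of objects of two kinds:

- objects induced from proper subgroups of $E'$;
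- objects $\operatorname{Fr}_i(X)^{\otimes E'}\otimes_kW$, with $W$ a finite-dimensional $kE'$-module.

A generic $x'=\sum_{i>1}t_i(g_i-1)$ acts freely on $\operatorname{Hom}(P_S,-)$ of each of these. For the first kind, the rank variety is a proper subvariety. For the second, filter $W$ by trivial modules and use induction.

Hence $x'$ acts freely on the positive-degree cohomology of $\langle g_1\rangle$ with coefficients in $U=\operatorname{Hom}(P_S,X^{\otimes E})$. Put $x_1=g_1-1$. The Hochschild–Serre spectral sequence for $U$ over $k[x_1,x']/(x_1^p,x'^p)$ is concentrated on the two axes, with entries of bounded dimension. So $U$ has complexity at most one over this algebra.

The dimension of the rank variety equals the complexity [Ca]. Thus some linear combination of $x_1$ and $x'$ acts freely on $U$. Freeness is an open condition on $t$. ∎

**Proposition 6.3.** *For every commutative algebra $A$ in $\mathcal C$ there is $N\in\operatorname{thick}(\mathcal E)\subseteq D^b(\mathcal C)$ with $\langle N\rangle=\langle A\rangle$.*

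*Proof.* By Lemmas 6.1 and 6.2, we can choose $E$ and $x=x_t$ so that both Tate cohomology objects of $x$ on $Y=A^{\otimes E}$ have all their composition factors in $\mathcal E$.

Put $Y_0=Y/x^{p-1}Y$ and $Y_1=\ker x$. By Lemma 2.2, choose a nonzero idempotent $\varepsilon\in k\Sigma_m$ with $\varepsilon(Y_0\oplus Y_1)^{\otimes m}=0$. Consider the complex
$$U=\big(Y_0\xrightarrow{x}Y\xrightarrow{x^{p-1}}Y\xrightarrow{x}\cdots\xrightarrow{x}Y\xrightarrow{x^{p-1}}Y_1\big)$$
in degrees $0,\dots,2m$, and put $N=\varepsilon U^{\otimes m}$. The cohomology objects of $U$ are the Tate cohomology objects above. So $U$ and $N$ lie in $\operatorname{thick}(\mathcal E)$.

The end terms of $U$ sit in even degrees. Hence $\varepsilon$ kills the part of the graded object $U^{\otimes m}$ that involves only end terms. Every term of $N$ is therefore a summand of an object of the form $Y\otimes Z$. Thus $N\in\langle A\rangle$.

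Since $A$ is commutative, the unit $\mathbf 1\to Y$ and the multiplication $Y\to A$ are $E$-equivariant. Put $W=\bigoplus_{i=0}^mk[-2i]$. Placing these maps in the even degrees gives chain maps
$$W\otimes\mathbf 1\to U\to W\otimes A,$$
whose composite is induced by the unit of $A$. Taking $m$-th tensor powers and multiplying in $A$ gives $\Sigma_m$-equivariant maps
$$W^{\otimes m}\otimes\mathbf 1\to U^{\otimes m}\to W^{\otimes m}\otimes A.$$
As $\dim W\ge m$, we have $\varepsilon W^{\otimes m}\neq0$. So the unit of $A$ factors through a shift of $N$. Hence $A$ is a retract of a shift of $A\otimes N$, and $A\in\langle N\rangle$. ∎

**Theorem 6.4.** *Assume* (Fg). *Let $A$ be a commutative algebra in $\mathcal C$. If $M\in D^b(\mathcal C)$ and $V(M)\subseteq V(A)$, then $M\in\langle A\rangle$.*

*Proof.* Take $N$ as in Proposition 6.3, so that $V(N)=V(A)$.

Let $\Pi'\leq\Pi$ be generated by $z$ and a Sylow $p$-subgroup. If $z\ne1$, consider $k[v^{\pm1}]$, where $v$ has degree one, $zv=-v$, and the Sylow subgroup acts trivially; put $w=v^2$. If $z=1$, consider $k[w^{\pm1}]$ with $w$ invariant of degree two. In both cases this is a commutative graded algebra over $(\Pi',z)$.

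Coinducing to $\Pi$ gives a commutative algebra $\mathcal O$ in the category $\mathcal T'$ of $\mathbf 1[w^{\pm1}]$-modules in $\mathcal T$. It is compact in $\mathcal T'$. Its unit splits, because $[\Pi:\Pi']$ is prime to $p$. We now work in $\mathcal T'$, whose unit has endomorphism ring $H[w^{\pm1}]$.

For $X\in\mathcal E$, the $\mathcal O$-module $\mathcal O\otimes X$ has a finite filtration by shifts of $\mathcal O$. Thus $\mathcal O\otimes N$ lies in $\operatorname{thick}(\mathcal O)\simeq\operatorname{Perf}(B)$, where $B=\operatorname{RHom}(\mathbf 1,\mathcal O)$. By (Fg), $\pi_*B$ is finite over $H[w^{\pm1}]$. Theorem C gives an ideal $J$ of $\pi_*B$ with
$$\operatorname{thick}(\mathcal O\otimes N)=\operatorname{thick}(\mathcal O/\!\!/J).\tag{4}$$

Let $\mathfrak p$ be a prime of $H[w^{\pm1}]$ in the support of $N$, and put $G=(\mathbf 1/\!\!/\mathfrak p)_{\mathfrak p}$. The ring $\pi_*B$ acts on $\mathcal O\otimes G$ through a graded artinian ring. So $\mathcal O\otimes G=G'\oplus G''$, where $J$ is nilpotent on $G'$ and acts as the unit ideal on $G''$.

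By (4), $G'\in\operatorname{Loc}^\otimes(N)$ and $N\otimes G''=0$. Hence $G'\otimes G''=0$. Since $G$ is a retract of $G'\oplus G''$ and $N\otimes G\ne0$, we have $G'\ne0$. Lemma 2.1 gives $G''=0$, so $L_N\otimes G=0$.

This holds at every prime in the support of $M$. So $L_N\otimes M[w^{\pm1}]=0$, and therefore $M\in\langle N\rangle=\langle A\rangle$. ∎

## 7. The diagonal and the proof of Theorem A

Assume (Fg), and let $R$ be the even part of $H$. The category $\mathcal C\boxtimes\mathcal C$ satisfies (Fg), with cohomology ring $H\otimes H$. Put $\mathcal T_2=\operatorname{Ind}D^b(\mathcal C\boxtimes\mathcal C)$. For $a\in R$, write $\delta a=a\otimes1-1\otimes a$.

The tensor product is an exact symmetric monoidal functor $\Delta^*\colon\mathcal C\boxtimes\mathcal C\to\mathcal C$ that preserves projectives. Its right adjoint $\Delta_*$ is therefore exact, and $\mathcal A=\Delta_*\mathbf 1$ is a commutative algebra in $\mathcal C\boxtimes\mathcal C$.

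Since $\operatorname{Ext}^*(\mathbf 1,\mathcal A)=H$, the variety of $\mathcal A$ contains the diagonal. Let $a_1,\dots,a_m$ be homogeneous algebra generators of $R$. Theorem 6.4 gives the key fact
$$K_\Delta:=\mathbf 1/\!\!/(\delta a_1,\dots,\delta a_m)\in\langle\mathcal A\rangle.\tag{5}$$

Fix $\mathfrak p\in\operatorname{Spec}R$ and put $G=(\mathbf 1/\!\!/\mathfrak p)_{\mathfrak p}$. Call an object of $\mathcal T$ **$\mathfrak p$-bounded** if it is $\mathfrak p$-local and killed by a power of $\mathfrak p$. Write $\mathcal T^c$ for the compact objects.

**Proposition 7.1.** *Let $M\ne0$ be $\mathfrak p$-bounded. Then $G\in\operatorname{thick}(M\otimes\mathcal T^c)$. If $\operatorname{Hom}^*(X,M)$ has finite length over $R_{\mathfrak p}$ for all compact $X$, then also $M\in\operatorname{thick}(G\otimes\mathcal T^c)$.*

*Proof.* Choose homogeneous $h_1,\dots,h_d\in R$ giving a transcendence basis of $R/\mathfrak p$, and let $\kappa$ be the graded fraction field of $k[h_1,\dots,h_d]$. Choose $r$ so that $\mathfrak p^r$ kills $M$ and $G$. Then $\bar R=R_{\mathfrak p}/\mathfrak p^r$ is finite over $\kappa$.

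Let $\mathfrak P\subset R\otimes R$ be the preimage of $\mathfrak p$ under multiplication. Let $q_*\colon\mathcal T_2\to\mathcal T$ be right adjoint to $X\mapsto\mathbf 1\boxtimes X$. Define
$$\Theta=\big((M\boxtimes G)/\!\!/(\delta h_1,\dots,\delta h_d)\big)_{\mathfrak P},\qquad\Psi(Z)=q_*(Z\otimes\Theta).$$
The functor $\Psi$ is exact, and it has the following three properties.

*(a) $\Psi(\mathcal A\otimes Z)$ is a nonempty finite sum of shifts of $\Delta^*Z\otimes M\otimes G$.*

This follows from the projection formula, together with $q_*\Delta_*=\mathrm{id}$ and $\Delta^*(\delta h_i)=0$.

*(b) $\Psi(Z)\in\operatorname{thick}\Psi(Z\otimes K_\Delta)$.*

The ideals $\mathfrak p\otimes1$ and $1\otimes\mathfrak p$ and the elements $\delta h_i$ act nilpotently on $\Theta$. Together they generate an ideal primary to the maximal ideal of $(R\otimes R)_{\mathfrak P}$, because $\bar R\otimes_\kappa\bar R$ is graded artinian. So each $\delta a_i$ is nilpotent on $\Theta$, which gives (b).

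*(c) For compact $X,X'$, the object $\Psi(X\boxtimes X')$ is a sum of shifts of $X'\otimes G$. The sum is nonempty if $W=\operatorname{Hom}^*(\mathbf 1,X\otimes M)$ is nonzero, and finite if $W$ has finite length.*

Let $S$ be compact and put $U=\operatorname{Hom}^*(S,X'\otimes G)$. By the Künneth formula,
$$\operatorname{Hom}^*\big(\mathbf 1\boxtimes S,\ (X\otimes M)\boxtimes(X'\otimes G)\big)=W\otimes_kU.$$
This module is free over $\kappa\otimes_k\kappa$, so the $\delta h_i$ form a regular sequence on it. Hence
$$\operatorname{Hom}^*(S,\Psi(X\boxtimes X'))=(W\otimes_\kappa U)_{\mathfrak P}=(W\otimes_\kappa\bar R)_{\mathfrak P}\otimes_{\bar R}U.$$

The $\bar R$-module $(W\otimes_\kappa\bar R)_{\mathfrak P}$ is a direct summand of the free module $W\otimes_\kappa\bar R$, and it surjects onto $W$. Since $\bar R$ is graded artinian local, it is free, with a basis of the form $w_\alpha\otimes1$. The classes $w_\alpha$ define a map from a sum of shifts of $X'\otimes G$ to $\Psi(X\boxtimes X')$. This map is an isomorphism on every $\operatorname{Hom}^*(S,-)$, which proves (c).

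Now choose $X$ with $W\ne0$. By (c), $G\in\operatorname{thick}\Psi(X\boxtimes\mathbf 1)$. By (b), (5) and (a), it follows that $G\in\operatorname{thick}(M\otimes G\otimes\mathcal T^c)$. Since $M\otimes G=M/\!\!/\mathfrak p$, this proves the first assertion.

For the second, $M\in\operatorname{thick}(M\otimes G)=\operatorname{thick}\Psi(\mathcal A)$ by (a). The object $\mathcal A$ has a finite filtration by objects $X\boxtimes X'$, so (c) applies. ∎

**Proof of Theorem A.** The local-to-global principles hold for tensor triangulated categories with such an action [BIK2, BIK4]. So it suffices to prove minimality at each prime $\mathfrak p$.

*Stratification.* Let $0\ne Y\in\Gamma_{\mathfrak p}\mathcal T$. Then $Y/\!\!/\mathfrak p$ is nonzero and $\mathfrak p$-bounded. Proposition 7.1 gives $G\in\operatorname{Loc}^\otimes(Y)$. Hence $\operatorname{Loc}^\otimes(Y)=\Gamma_{\mathfrak p}\mathcal T$.

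*Costratification.* Let $\Lambda^{\mathfrak p}\mathcal T$ be the subcategory of $\mathfrak p$-local, $\mathfrak p$-complete objects. By [BIK4, §5], it is generated as a colocalising subcategory by the objects representing the functors
$$\operatorname{Hom}_R\big(\operatorname{Hom}^*(C/\!\!/\mathfrak p,-),\,I(\mathfrak p)\big),\qquad C\in\mathcal T^c,$$
where $I(\mathfrak p)$ is the graded injective hull of $R/\mathfrak p$. These objects are $\mathfrak p$-bounded, and by (Fg) they satisfy the finite length condition of Proposition 7.1. So they lie in $\operatorname{thick}(G\otimes\mathcal T^c)$.

Let $0\ne Y\in\Lambda^{\mathfrak p}\mathcal T$. Then $Y/\!\!/\mathfrak p$ is $\mathfrak p$-bounded, and it is nonzero because $Y$ is complete. The Hom-closed colocalising subcategory generated by $Y$ is closed under tensoring with compact objects. By Proposition 7.1 it contains $G$. Hence it contains all the generators above, and it equals $\Lambda^{\mathfrak p}\mathcal T$.

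*Consequences.* The unit has full support. So stratification and costratification give the classifications in (1), the classification of thick ideals of compact objects, and the formula (3) [BIK2, BIK4]. Then [Ba, Theorem 5.2] gives (2) for $D^b(\mathcal C)$. The projective objects generate the ideal corresponding to the closed point of $\operatorname{Spec}H$. Localising away from it gives the statements for the stable categories. ∎

## References

- [Ba] P. Balmer, The spectrum of prime ideals in tensor triangulated categories, J. Reine Angew. Math. 588 (2005).
- [BBIKP] T. Barthel, D. Benson, S. Iyengar, H. Krause, J. Pevtsova, Lattices over finite group schemes and stratification, arXiv preprint (2023).
- [BCHV] T. Barthel, N. Castellana, D. Heard, G. Valenzuela, On stratification for spaces with Noetherian mod $p$ cohomology, Amer. J. Math. 144 (2022).
- [BCR] D. Benson, J. Carlson, J. Rickard, Thick subcategories of the stable module category, Fund. Math. 153 (1997).
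- [BE] D. Benson, P. Etingof, On cohomology in symmetric tensor categories in prime characteristic, Homology Homotopy Appl. 24 (2022); arXiv:2008.13149.
- [BIK1] D. Benson, S. Iyengar, H. Krause, Local cohomology and support for triangulated categories, Ann. Sci. Éc. Norm. Supér. 41 (2008).
- [BIK2] D. Benson, S. Iyengar, H. Krause, Stratifying triangulated categories, J. Topol. 4 (2011).
- [BIK3] D. Benson, S. Iyengar, H. Krause, Stratifying modular representations of finite groups, Ann. of Math. 174 (2011).
- [BIK4] D. Benson, S. Iyengar, H. Krause, Colocalizing subcategories and cosupport, J. Reine Angew. Math. 673 (2012).
- [BIKP1] D. Benson, S. Iyengar, H. Krause, J. Pevtsova, Stratification for module categories of finite group schemes, J. Amer. Math. Soc. 31 (2018).
- [BIKP2] D. Benson, S. Iyengar, H. Krause, J. Pevtsova, Stratification and duality for unipotent finite supergroup schemes, arXiv:2010.10430.
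- [BPW] P. Bergh, J. Plavnik, S. Witherspoon, Support varieties for finite tensor categories: the tensor product property, arXiv:2306.16082.
- [Ca] J. Carlson, The varieties and the cohomology ring of a module, J. Algebra 85 (1983).
- [CF] K. Coulembier, J. Flake, The Benson–Etingof–Ostrik conjecture for finite tensor categories, arXiv:2610.04096.
- [CLM] F. Cohen, T. Lada, J. P. May, The Homology of Iterated Loop Spaces, Lecture Notes in Math. 533 (1976).
- [De] P. Deligne, Catégories tensorielles, Mosc. Math. J. 2 (2002).
- [DHS] E. Devinatz, M. Hopkins, J. Smith, Nilpotence and stable homotopy theory I, Ann. of Math. 128 (1988).
- [Dr] C. Drupieski, Cohomological finite-generation for finite supergroup schemes, Adv. Math. 288 (2016).
- [EO1] P. Etingof, V. Ostrik, Finite tensor categories, Mosc. Math. J. 4 (2004).
- [EO2] P. Etingof, V. Ostrik, On the Frobenius functor for symmetric tensor categories in positive characteristic, J. Reine Angew. Math. 773 (2021).
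- [FP] E. Friedlander, J. Pevtsova, $\Pi$-supports for modules for finite group schemes, Duke Math. J. 139 (2007).
- [GM] J. Greenlees, J. P. May, Derived functors of $I$-adic completion and local homology, J. Algebra 149 (1992).
- [Ma] A. Mathew, Residue fields for a class of rational $\mathbf E_\infty$-rings and applications, J. Pure Appl. Algebra 221 (2017).
- [NVY] D. Nakano, K. Vashaw, M. Yakimov, On the spectrum and support theory of a finite tensor category, arXiv:2112.11170.
- [Os] V. Ostrik, On symmetric fusion categories in positive characteristic, Selecta Math. 26 (2020).
- [Ra] D. Ravenel, Nilpotence and Periodicity in Stable Homotopy Theory, Ann. of Math. Studies 128 (1992).
- [Ri] F. Riedel, Nilpotence phenomena over $\mathbb E_\infty$-rings in positive characteristic, arXiv:2508.12462.
- [Sh] A. Sherman, Semi-exact functors and the conjecture of Coulembier and Flake, arXiv:2611.24471.
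- [Sp] T. Springer, Linear Algebraic Groups, 2nd ed., Birkhäuser (1998).
- [V8] Tensor triangular geometry for the higher Verlinde category $\mathbf{Ver}_8^+$, arXiv:2612.02509.
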